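\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[pdftex]{hyperref}
\hypersetup{colorlinks=true, linkcolor=black, citecolor=black}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathsf E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\seq}{\subseteq}
\newcommand{\longc}{,\dotsc,}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{claim}{section}

\title{Small doubling and progressions of low rank}
\author{Claude}
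\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
We show that if a finite subset $A$ of an abelian group satisfies
$|2A|\le K|A|$, then $2A-2A$ contains a coset progression of size
$\Omega_K(|A|)$ and rank $O(\log^2 2K)$, and $2A$ contains $99\%$ of a
translate of this progression. This lowers the exponent in the rank bounds of
Sanders and Fei, but gives no explicit bound for the size. We derive the
result from a theorem on product sets in arbitrary compact groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

For a finite subset $A$ of an abelian group, let $2A:=\{a+b\colon a,b\in A\}$.
It is generally expected that if $|2A|\le K|A|$, then the number of dimensions
needed to describe $A$ and its sumsets is about $\log K$. In the cyclic groups
$\Z_n$, the theorems of Deshouillers and Freiman~\cite{b:df} and of
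Lev~\cite{b:lev} confirm this in a very precise form for $K<2.04$ and
$K<\frac94$, respectively: apart from the sets meeting just three cosets of a
subgroup, $A$ is dense in a coset progression of rank at most one.

In this paper $K$ is arbitrary, and we look for a progression of low rank
\emph{inside} the sumsets of $A$. Our main result is as follows; the terms
used are defined in Section~\ref{s:not}.

\begin{theorem}\label{t:main}
For any $K\ge1$ and $0<\eps<\frac12$ there exists $c=c(K,\eps)>0$ with the
following property. If $A$ is a finite, nonempty subset of an abelian group
with $|2A|\le K|A|$, then there is a proper coset progression $Q$ of rank at
most
  $$ 700\,\eps^{-2}(2+\log K)^2 $$
such that
\begin{itemize}
\item[i)] $|Q|\ge c|A|$;
\item[ii)] $Q\seq 2A-2A$;
\item[iii)] $|(x+Q)\cap 2A|\ge(1-\eps)|Q|$ for some group element $x$.
\end{itemize}
\end{theorem}

The rank cannot be made smaller than $\lfloor\log_2K\rfloor$. To see this,
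let $A$ be a large cube in $\Z^d$ (or a Freiman-isomorphic copy of it in a
cyclic group); then $|2A|<2^d|A|$, while any coset progression of rank less
than $d$ in $2A-2A$ has $o(|A|)$ elements.

Results of this kind go back to Bogolyubov~\cite{b:bog} and
Ruzsa~\cite{b:ruz}. Chang~\cite{b:ch} obtained a rank polynomial in $K$, and
the first polylogarithmic bound is due to Sanders.

\begin{theorem}[{\cite[Theorem~1.1]{b:san}}]\label{t:sanders}
If $A$ is a finite, nonempty subset of an abelian group with $|2A|\le K|A|$,
then $2A-2A$ contains a proper coset progression of rank $O(\log^62K)$ and
size at least $\exp(-O(\log^62K\,\log\log16K))\,|A|$.
\end{theorem}

For sets of density $\alpha$ in a finite abelian group, the method
of~\cite{b:san} gives a Bohr set of rank $O(\log^4(2/\alpha))$ in $2A-2A$.
Fei~\cite[Corollaries~1.9 and~1.10]{b:fei} has recently brought the exponent
down to $3$, both for Bohr sets contained in $2A-2A$ and for Bohr sets almost
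contained in $2A$. In the groups of bounded exponent, Polcyn, Reiher, and
Schoen~\cite{b:prs} reach the exponent $2$ using more summands; see also
Hosseini, Kelley, and Lovett~\cite{b:hkl}.

Theorem~\ref{t:main} gives the exponent $2$ with no additional summands. We
stress that the improvement concerns the rank only. Our proof does not
estimate $c(K,\eps)$, whereas the results just quoted come with strong bounds
for the size. In particular, we get nothing new in the groups of bounded
exponent, where the size is the only issue. The theorem is of interest
primarily for the cyclic groups and the integers.

The theorem should not be confused with the Freiman--Bilu theorem
(see~\cite{b:gt}), by which a small-doubling set of integers can be
\emph{covered} with few translates of a progression of rank about $\log_2K$.
A dense subset of an interval is covered by a progression of rank one, but
this gives no information on the progressions contained in its sumsets.

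We deduce Theorem~\ref{t:main} from the following statement about two dense
sets.

\begin{theorem}\label{t:dense}
For any $\alpha_0>0$ and $0<\eps<\frac12$ there exist $\rho>0$ and $q\ge1$
with the following property. Suppose that $A$ and $B$ are subsets of a finite
abelian group $G$, of densities $\alpha,\beta\ge\alpha_0$, and let
$K:=|A+B|/|A|$ and $L:=|A+B|/|B|$. Then there are a subgroup $G'\le G$ of
index at most $q$, and a Bohr set $\cB$ in $G'$ of radius $\rho$ and rank at
most
\begin{equation}\label{e:rank}
  \min\Big\{ \frac5\eps\,\log\frac1\alpha\,\log\frac1\beta,\
                      \frac{700}{\eps^2}\,(2+\log K)(2+\log L) \Big\},
\end{equation}
such that every nonempty set $P\seq\cB$ has a translate with at least
$(1-\eps)|P|$ elements in $A+B$.
\end{theorem}

\begin{remark}\label{r:diff}
Taking $P=\{0,y\}$ with $y\in\cB$, and using $\eps<\frac12$, we see that a
translate of $P$ lies entirely in $A+B$. Hence $\cB\seq(A+B)-(A+B)$.
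\end{remark}

In a cyclic group, a subgroup of index at most $q$ is a Bohr set of rank one,
with any radius not exceeding $1/q$. Letting $\eps=0.49$, we thus get the
following corollary.

\begin{corollary}\label{c:cyclic}
If $A\seq\Z_n$ has density at least $\alpha$, then $2A-2A$ contains a Bohr set
of rank at most $11\log^2(1/\alpha)+1$ whose radius depends only on $\alpha$.
\end{corollary}

For $n$ prime, it follows by Dirichlet's principle that $2A-2A$ contains an
arithmetic progression of length $c(\alpha)\,n^{1/(11\log^2(1/\alpha)+1)}$.
Here the unspecified radius affects the constant factor, but not the exponent.

\begin{proof}[Deduction of Theorem~\ref{t:main} from Theorem~\ref{t:dense}]
We use two results of Green and Ruzsa~\cite{b:gr}. The first is that a finite
set $A$ with $|2A|\le K|A|$ is Freiman $s$-isomorphic to a subset of a finite
abelian group of order at most $C(K,s)|A|$. The second is that a Bohr set of
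rank $r$ and radius $\rho$ in a finite abelian group $G'$ contains a proper
coset progression of rank at most $r$ and size at least $c(r,\rho)|G'|$, with
$c(r,\rho)>0$.

Let $\psi\colon A_0\to A$ be a Freiman $12$-isomorphism, where $A_0$ has
density at least $1/C(K,12)$ in a finite abelian group. We have
$|2A_0|\le K|A_0|$. Apply Theorem~\ref{t:dense} with both sets equal to $A_0$,
halve the radius of the resulting Bohr set $\cB$, and let $Q_0$ be a large
proper coset progression in the smaller Bohr set. The rank and the size of
$Q_0$ are as required, and by Remark~\ref{r:diff}, both $Q_0$ and $Q_0-Q_0$
are contained in $\cB\seq2A_0-2A_0$. Some translate of $Q_0$ has at least
$(1-\eps)|Q_0|$ elements in $2A_0$, and we write this translate as
$y+(Q_0-z)$ with $y\in2A_0$ and $z\in Q_0$.

Extending $\psi$ additively, we get Freiman $2$-isomorphisms from $2A_0-2A_0$
onto $2A-2A$, and from $4A_0-2A_0$ onto $4A-2A$. The former takes $Q_0$ to a
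proper coset progression $Q\seq2A-2A$ of the same rank and size. The latter
takes $2A_0$ onto $2A$, and $y+(Q_0-z)$ onto $\psi(y)-\psi(z)+Q$.
\end{proof}

In its turn, Theorem~\ref{t:dense} follows from a result on compact groups,
which need not be commutative. In this setting there are no unspecified
constants.

\begin{theorem}\label{t:compact}
Let $f_0$ and $g_0$ be bounded probability densities on a compact group $G$.
Write $S:=\{z\in G\colon f_0*g_0(z)>0\}$ and $\sigma:=\mu(S)$, and let
$0<\eps<\frac12$. Then there is a closed subgroup $H\le G$ such that $S$ has
density at least $1-\eps$ in some $H$-coset, and both of the following hold:
\begin{itemize}
\item[i)] $\codim H\le4\eps^{-1}\log\|f_0\|_\infty\,\log\|g_0\|_\infty$;
\item[ii)] $\codim H\le600\,\eps^{-2}\big(2+\log(\sigma\|f_0\|_\infty)\big)
                                  \big(2+\log(\sigma\|g_0\|_\infty)\big)$.
\end{itemize}
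\end{theorem}

For instance, if $A,B\seq G$ are compact sets of positive measure with
$\mu(AB)\le K\min\{\mu(A),\mu(B)\}$, then the product set $AB$ contains $99\%$
of a coset of a closed subgroup of codimension $O(\log^22K)$.

There remains a gap between $\log K$ and $\log^2K$. The following is the part
of the polynomial Bogolyubov conjecture that concerns the rank; we have not
been able to prove it.

\begin{conjecture}
If assertion iii) is dropped, then Theorem~\ref{t:main} holds with rank
$O(\log2K)$.
\end{conjecture}

The bounds of Sanders and Fei rely on almost-periodicity, a technique
introduced by Croot and Sisask~\cite{b:cs}. Our argument is different, and is
rather short. We keep the set $S$, but discard the original summands,
replacing them with a pair of densities which are as spread out as possible
while their convolution stays mostly within $S$. The optimal pair turns out to
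be \emph{exactly} invariant under a subgroup of small codimension. The reason
is that translating the two densities in opposite directions does not affect
their convolution. Hence, every direction in which they are not invariant
contributes a singular value $1$ to a certain integral operator, and this
operator has a small Hilbert--Schmidt norm.

The ingredients have their precedents. Studying the optimizer of an entropy
functional is the strategy of Gowers, Green, Manners, and Tao~\cite{b:ggmt}.
Infinitesimal translations are used by Heilman and Tarter~\cite{b:ht} to show
that certain optimal partitions of the Gaussian space are low-dimensional.
Bounding a multiplicity by a Hilbert--Schmidt norm is familiar from the
Peter--Weyl theorem and from Gowers's work on quasirandom groups~\cite{b:gow}.
The passage from finite to compact groups is a version of the limit
construction of Szegedy~\cite{b:sz}.

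Section~\ref{s:not} fixes the notation, and Section~\ref{s:key} contains the
lemma on which the whole argument rests. In Sections~\ref{s:ent}
and~\ref{s:doub} we apply the lemma to two extremal problems, corresponding to
the two estimates of Theorem~\ref{t:compact}. The theorem itself is proved in
Section~\ref{s:compact}, and Theorem~\ref{t:dense} is proved in
Section~\ref{s:final}.

\section{Notation}\label{s:not}

All logarithms are natural.

\subsection{Groups}

Compact groups are assumed to be Hausdorff, and may be disconnected. We denote
by $\mu$ the Haar probability measure, and all integrals are taken with
respect to it. A \emph{density} is a nonnegative function with integral $1$.
The convolution is defined by $f*g(z):=\int f(x)g(x^{-1}z)\,dx$; it is
continuous whenever $f$ and $g$ are bounded. On finite groups we write $\E$
instead of the integral. The Fourier coefficients of a function $f$ on a
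compact abelian group are $\wh f(\gamma):=\int f\overline\gamma$.

A closed subgroup $H\le G$ has \emph{codimension} $r$ if it contains a closed
normal subgroup $N$ of $G$ such that $G/N$ is a Lie group and
$\dim(G/N)-\dim(H/N)=r$. The \emph{density of $S$ in the coset $zH$} is the
measure of the set $\{h\in H\colon zh\in S\}$ in the group $H$.

\subsection{Progressions and Bohr sets}

A \emph{coset progression} of rank $r$ in an abelian group is a set of the
form
  $$ Q=H+\{g+n_1d_1+\dotsb+n_rd_r\colon 0\le n_i<N_i\}, $$
where $H$ is a finite subgroup. It is \emph{proper} if
$|Q|=|H|N_1\dotsb N_r$.

A \emph{Bohr set} of rank $r$ and radius $\rho$ in a finite abelian group $G$
is a set of the form $\{x\in G\colon|\chi_i(x)-1|\le\rho,\ 1\le i\le r\}$,
where $\chi_1\longc\chi_r$ are characters of $G$.

A \emph{Freiman $s$-isomorphism} is a bijection $\psi$ between two subsets of
abelian groups such that $\sum_{i=1}^sa_i=\sum_{i=1}^sb_i$ holds if and only
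if $\sum_{i=1}^s\psi(a_i)=\sum_{i=1}^s\psi(b_i)$.

\subsection{The bilinear form}

In Sections~\ref{s:key}--\ref{s:doub}, we let $G$ be a compact Lie group with
the Lie algebra $\fg$, and we fix a smooth function $\phi\colon G\to[0,1]$.
For integrable functions $f$ and $g$ we write
  $$ Tg(x):=\int\phi(xy)g(y)\,dy,\qquad T'f(y):=\int\phi(xy)f(x)\,dx, $$
and
  $$ W(f,g):=\iint\phi(xy)f(x)g(y)\,dx\,dy=\int f\cdot Tg=\int g\cdot T'f. $$
The functions $Tg$ and $T'f$ are smooth. As $f$ and $g$ run over all
densities, these functions take values in $[0,1]$ and form an equicontinuous
family.

For $X\in\fg$, the right and left derivatives of a function $f$ are
  $$ R_Xf(x):=\frac d{dt}\,f(xe^{tX})\Big|_{t=0},\qquad
     L_Xf(x):=\frac d{dt}\,f(e^{tX}x)\Big|_{t=0}. $$

\section{The stabilizer of a critical pair}\label{s:key}

In the applications of the following lemma, $f$ is a nondecreasing function of
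$Tg$, and $g$ is a nondecreasing function of $T'f$.

\begin{lemma}\label{l:key}
Suppose that $f$ and $g$ are continuously differentiable densities on $G$, and
that $p,p'\ge0$ are continuous functions such that
\begin{equation}\label{e:crit}
  R_Xf=p\cdot R_X(Tg)\quad\text{and}\quad L_Xg=p'\cdot L_X(T'f)
                                              \qquad\text{for all }X\in\fg.
\end{equation}
Then there is a closed subgroup $H\le G$ such that the average of $\phi$ over
some $H$-coset is at least $W(f,g)$, and for every real $c$ we have
\begin{equation}\label{e:bessel}
  \codim H\le\iint(c-\phi(xy))^2\,p(x)p'(y)\,dx\,dy.
\end{equation}
\end{lemma}

\begin{proof}
For $X\in\fg$, let $u_X:=R_X(Tg)$ and $v_X:=L_X(T'f)$. By the invariance of
the Haar measure, we have $Tg(xe^{tX})=\int\phi(xy)g(e^{-tX}y)\,dy$.
Differentiating this identity and its counterpart for $T'f$, we get
  $$ u_X=-T(L_Xg)\quad\text{and}\quad v_X=-T'(R_Xf). $$
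Along with~\eqref{e:crit}, this shows that for all $X,Y\in\fg$,
\begin{equation}\label{e:gram}
  \int p\,u_Xu_Y=\int R_Xf\cdot u_Y=-W(R_Xf,L_Yg)
                                   =\int v_X\cdot L_Yg=\int p'\,v_Xv_Y.
\end{equation}
Denote the common value by $J(X,Y)$. The first expression shows that $J$ is a
symmetric, positive semidefinite bilinear form on $\fg$.

We have $J(X,X)=0$ if and only if the continuous function $p\,u_X^2$ vanishes
identically; that is, if and only if $R_Xf=p\,u_X$ vanishes identically. Thus,
the kernel of $J$ is the Lie algebra of the closed subgroup
  $$ H_0:=\{h\in G\colon f(xh)=f(x)\text{ for all }x\in G\}, $$
and the rank of $J$ is $r:=\codim H_0$.

Choose $X_1\longc X_r\in\fg$ orthonormal with respect to $J$, and consider the
space $L^2(G\times G)$ with the measure $p(x)p'(y)\,dx\,dy$.
By~\eqref{e:gram}, the functions $u_{X_i}(x)v_{X_i}(y)$ with $1\le i\le r$ are
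orthonormal in this space. Since $\int R_{X_i}f=0$, the inner product of the
$i$th of them with the function $c-\phi(xy)$ is
  $$ \iint(c-\phi(xy))\,R_{X_i}f(x)\,L_{X_i}g(y)\,dx\,dy
                                           =-W(R_{X_i}f,L_{X_i}g)=1. $$
By Bessel's inequality, $r$ does not exceed the right-hand side
of~\eqref{e:bessel}.

Finally, since $f$ is right-invariant under $H_0$, we have
  $$ W(f,g)=\iint f(x)g(y)\Big(\int_{H_0}\phi(xhy)\,dh\Big)dx\,dy. $$
Hence, there are $x,y\in G$ for which the inner integral is at least $W(f,g)$.
The set $xH_0y$ is a coset of the subgroup $H:=y^{-1}H_0y$, which has
codimension $r$.
\end{proof}

\section{The case of dense sets}\label{s:ent}

\begin{proposition}\label{p:ent}
Let $a,b,\Lambda>0$, and suppose that $f_0\le e^a$ and $g_0\le e^b$ are
densities on $G$. Write $\delta:=1-W(f_0,g_0)+2/\Lambda$. Then there is a
closed subgroup $H\le G$ with $\codim H\le ab\Lambda^2\delta$ such that the
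average of $\phi$ over some $H$-coset is at least $1-\delta$.
\end{proposition}

\begin{proof}
For a density $f$ let $D(f):=\int f\log f$; thus, $D(f)\ge0$. We maximize the
functional
  $$ \Psi(f,g):=\Lambda W(f,g)-\frac1a\,D(f)-\frac1b\,D(g) $$
over all pairs of densities.

Given $g$, let $f_g$ be the density proportional to $e^{a\Lambda Tg}$. The
identity
  $$ \Lambda W(f,g)-\frac1a\,D(f)
          =\frac1a\,\log\int e^{a\Lambda Tg}-\frac1a\int f\log\frac f{f_g} $$
shows that $f_g$ is the unique maximizer of $\Psi(\cdot,g)$. In the same way,
the unique maximizer of $\Psi(f,\cdot)$ is the density $g_f$ proportional to
$e^{b\Lambda T'f}$. The densities $f_g$ and $g_f$ form a uniformly bounded,
equicontinuous family. Take a maximizing sequence for $\Psi$, and in each of
its terms replace first $f$, and then $g$, with the corresponding maximizer.
By the Arzel\`a--Ascoli theorem, the new sequence has a uniformly convergent
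subsequence, and the limit $(f,g)$ maximizes $\Psi$.

By the uniqueness, $f=f_g$ and $g=g_f$. Therefore $f$ and $g$ are smooth and
satisfy~\eqref{e:crit} with $p=a\Lambda f$ and $p'=b\Lambda g$. Also, since
$D(f_0)\le a$ and $D(g_0)\le b$, we have
  $$ \Lambda W(f,g)\ge\Psi(f,g)\ge\Psi(f_0,g_0)\ge\Lambda W(f_0,g_0)-2, $$
whence $W(f,g)\ge1-\delta$. It remains to apply Lemma~\ref{l:key} with $c=1$,
observing that
  $$ \iint(1-\phi(xy))^2\,p(x)p'(y)\,dx\,dy
                  \le ab\Lambda^2(1-W(f,g))\le ab\Lambda^2\delta. \qedhere $$
\end{proof}

\section{The case of small doubling}\label{s:doub}

If $\phi$ is supported on a very small set, then the estimate of
Proposition~\ref{p:ent} is wasteful, since the entropy rewards moving mass to
the rest of the group. We therefore replace $f\log f$ with a power of $f$
slightly larger than the first. This forces the optimal densities to have
small supports.

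\begin{proposition}\label{p:doub}
Let $a,b\ge2$, $\sigma>0$, and $0<\eps<\frac12$, and write
$\Lambda:=3+3/\eps$. Suppose that $\int\phi\le\sigma$, and that
$f_0\le e^a/\sigma$ and $g_0\le e^b/\sigma$ are densities with
$W(f_0,g_0)^\Lambda\ge1/e$. Then there is a closed subgroup $H\le G$ with
$\codim H\le600\,\eps^{-2}ab$ such that the average of $\phi$ over some
$H$-coset is at least $1-\eps$.
\end{proposition}

\begin{proof}
For densities $f\in L^{1+1/a}(G)$ and $g\in L^{1+1/b}(G)$, let
  $$ I(f):=\sigma^{1/a}\int f^{1+1/a},\quad
     I'(g):=\sigma^{1/b}\int g^{1+1/b},\quad
     \Psi(f,g):=\frac{W(f,g)^\Lambda}{I(f)I'(g)}. $$
We have $I(f_0)\le e$ and $I'(g_0)\le e$, whence $\Psi(f_0,g_0)\ge e^{-3}$.

By Jensen's inequality, $I\ge\sigma^{1/a}$ and $I'\ge\sigma^{1/b}$. Since
$W\le1$, it follows that $\Psi$ is bounded, and that $I$ and $I'$ are bounded
along a maximizing sequence. We pass to a subsequence which converges weakly
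in $L^{1+1/a}\times L^{1+1/b}$; the limit is a pair of densities. Along this
subsequence the functions $Tg$ converge pointwise and therefore, being
equicontinuous, uniformly. Consequently, the values of $W$ converge to its
value at the limit. As $I$ and $I'$ are weakly lower semicontinuous, the limit
maximizes $\Psi$.

From now on, $(f,g)$ denotes a maximizer, and we abbreviate $W:=W(f,g)$.

\begin{claim}\label{m:size}
We have $W\ge e^{-\eps}$ and $I(f)I'(g)\le e^3$.
\end{claim}

\begin{proof}
The second estimate follows from $\Psi(f,g)\ge e^{-3}$ and $W\le1$. For the
first, we notice that $0\le Tg\le1$ and $\int Tg=\int\phi\le\sigma$. Hence, by
H\"older's inequality,
  $$ W\le\|f\|_{1+1/a}\,\|Tg\|_{a+1}\le\|f\|_{1+1/a}\,\sigma^{1/(a+1)}. $$
This gives $I(f)\ge W^{1+1/a}\ge W^{3/2}$, and similarly $I'(g)\ge W^{3/2}$.
As a result,
  $$ e^{-3}\le\Psi(f,g)\le W^{\Lambda-3}=W^{3/\eps}. \qedhere $$
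\end{proof}

Write $M:=\int f^{1+1/a}$ and $\lambda:=\Lambda a/(a+1)$, and let
  $$ u:=1+\lambda\Big(\frac{Tg}W-1\Big),\qquad u_+:=\max\{u,0\}. $$

\begin{claim}\label{m:EL}
We have $f=(Mu_+)^a$ almost everywhere.
\end{claim}

\begin{proof}
Let $h$ be a bounded density. The right derivative of $\log\Psi((1-t)f+th,g)$
at $t=0$ is
  $$ \Lambda\Big(\frac1W\int h\,Tg-1\Big)
                 -\Big(1+\frac1a\Big)\Big(\frac1M\int hf^{1/a}-1\Big)
     =\Big(1+\frac1a\Big)\int h\Big(u-\frac{f^{1/a}}M\Big), $$
and this derivative is nonpositive. Since $h$ is arbitrary, $u\le f^{1/a}/M$
almost everywhere. On the other hand, $\int fu=1=\int f^{1+1/a}/M$, so that
$u=f^{1/a}/M$ almost everywhere on the set where $f>0$. The claim follows.
\end{proof}

We may thus assume that $f=(Mu_+)^a$ everywhere. Since $a\ge2$, the function
$f$ is continuously differentiable, and the first equality
in~\eqref{e:crit} holds with
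  $$ p:=\frac{a\lambda}W\,M^au_+^{a-1}=\frac{a\lambda}W\,Mf^{1-1/a}. $$
We have $\lambda\ge\frac23\Lambda\ge6$. Therefore, wherever $f$ is positive,
  $$ Tg>\Big(1-\frac1\lambda\Big)W\ge\frac56\,e^{-1/2}>\frac12. $$
In view of $\int Tg\le\sigma$, the set where $f>0$ has measure at most
$2\sigma$, and then $\int f^{1-1/a}\le(2\sigma)^{1/a}$ by H\"older's
inequality. Consequently,
  $$ \int p\le\frac{a\Lambda}W\,M(2\sigma)^{1/a}
                                     \le\sqrt2\,\frac{a\Lambda}W\,I(f). $$
By the same argument, $g$ is continuously differentiable, and the second
equality in~\eqref{e:crit} holds with a continuous function $p'\ge0$
satisfying $\int p'\le\sqrt2\,b\Lambda W^{-1}I'(g)$.

We now apply Lemma~\ref{l:key} with $c=\frac12$. By Claim~\ref{m:size}, the
resulting subgroup $H$ has a coset on which the average of $\phi$ is at least
$e^{-\eps}\ge1-\eps$. Since $W^{-2}\le e$ and $\Lambda\le9/(2\eps)$, we also
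get
  $$ \codim H\le\frac14\int p\int p'
       \le\frac{ab\Lambda^2}{2W^2}\,I(f)I'(g)
       \le\frac{81\,e^4}8\,\frac{ab}{\eps^2}<600\,\frac{ab}{\eps^2}. \qedhere $$
\end{proof}

\section{Proof of Theorem~\ref{t:compact}}\label{s:compact}

It suffices to find one subgroup satisfying i) and another one satisfying ii),
each having a coset in which $S$ has density at least $1-\eps$. We can then
take the subgroup of the smaller codimension.

Let $F:=f_0*g_0$, and let $\tau>0$ be small. By the Peter--Weyl theorem, there
are a closed normal subgroup $N$ such that $G/N$ is a Lie group, and a smooth
real function $\psi$ on $G/N$ which, considered as a function on $G$,
satisfies $|\psi-F|\le\tau$. Fix a smooth function $\theta\colon\R\to[0,1]$
vanishing on $(-\infty,\tau]$ and equal to $1$ on $[2\tau,\infty)$, and let
$\phi:=\theta\circ\psi$. Then $\phi$ vanishes outside $S$, and $\phi=1$
wherever $F\ge3\tau$. Hence,
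  $$ \int\phi\le\sigma\quad\text{and}\quad\int\phi F\ge1-3\tau. $$

We replace $f_0$ and $g_0$ with their averages over the $N$-cosets. These
averages are densities on $G/N$ which obey the same upper bounds, and the
value of $W$ at this pair of densities is $\int\phi F$. If $\phi$ has average
at least $1-\eps$ over a coset in $G/N$, then $S$ has density at least
$1-\eps$ in the inverse image of this coset. Thus, we can work in $G/N$.

For i), let $a:=\log\|f_0\|_\infty$ and $b:=\log\|g_0\|_\infty$, with the
norms of the original densities. If $ab=0$, then one of the densities is
constant, $S=G$, and we take $H=G$. Otherwise, Proposition~\ref{p:ent} with
$\Lambda:=2/(\eps-3\tau)$ has $\delta\le\eps$, and gives a subgroup of
codimension at most
  $$ \frac{4ab\eps}{(\eps-3\tau)^2}. $$
For $\tau$ small enough this is less than $\lfloor4ab/\eps\rfloor+1$, and i)
follows since the codimension is an integer.

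For ii), we notice that $\sigma\|f_0\|_\infty\ge\sigma\|F\|_\infty\ge1$, and
similarly $\sigma\|g_0\|_\infty\ge1$. For $\tau$ small enough,
Proposition~\ref{p:doub} is therefore applicable with
$a:=2+\log(\sigma\|f_0\|_\infty)$ and $b:=2+\log(\sigma\|g_0\|_\infty)$.
\qed

\section{Proof of Theorem~\ref{t:dense}}\label{s:final}

Assume that the assertion fails for some $\alpha_0$ and $\eps$. Then for every
positive integer $j$ there are a finite abelian group $G_j$ and sets
$A_j,B_j\seq G_j$ of densities at least $\alpha_0$ for which it fails with
$\rho=1/j$ and $q=j$. Let $S_j:=A_j+B_j$, and let $r_j$ be the corresponding
value of~\eqref{e:rank}.

Fix a nonprincipal ultrafilter on the positive integers. Below, all limits are
taken along this ultrafilter, and ``almost all $j$'' refers to a set belonging
to it. Let $\Gamma$ be the ultraproduct of the character groups $\wh{G_j}$,
considered as a discrete group, and let $\Omega$ be the compact dual group of
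$\Gamma$. Every $\gamma\in\Gamma$ is represented by a sequence of characters
$\gamma_j\in\wh{G_j}$.

Given a trigonometric polynomial $t=\sum c_\gamma\gamma$ on $\Omega$, we write
$t_j:=\sum c_\gamma\gamma_j$. By the orthogonality of characters,
\begin{equation}\label{e:mean}
  \lim\E\,t_j=\int t.
\end{equation}
If $t$ is real, then so is $t_j$ for almost all $j$. Any sequence of elements
$x_j\in G_j$ determines a point $x\in\Omega$ by the rule
$\gamma(x):=\lim\gamma_j(x_j)$, and then $t(x)=\lim t_j(x_j)$. Choosing $x_j$
to minimize $t_j$, we conclude that
\begin{equation}\label{e:pos}
  t\ge0\quad\text{implies}\quad\lim\,\min t_j\ge0.
\end{equation}

\begin{claim}\label{m:limit}
There are measurable functions $u,v,s\colon\Omega\to[0,1]$ such that for every
trigonometric polynomial $t$,
  $$ \int ut=\lim\E\,1_{A_j}t_j,\quad \int vt=\lim\E\,1_{B_j}t_j,\quad
     \int st=\lim\E\,1_{S_j}t_j. $$
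\end{claim}

\begin{proof}
By~\eqref{e:mean} and~\eqref{e:pos}, the linear functional
$\ell(t):=\lim\E\,1_{A_j}t_j$ satisfies $0\le\ell(t)\le\int t$ whenever
$t\ge0$. Trigonometric polynomials are dense in $C(\Omega)$, and so $\ell$ is
given by a positive measure not exceeding $\mu$. We let $u$ be the
Radon--Nikodym derivative of this measure, and define $v$ and $s$ in the same
way.
\end{proof}

Let $F:=u*v$, and let $S$ be the open set on which $F$ is positive.

\begin{claim}\label{m:full}
We have $s=1$ almost everywhere on $S$.
\end{claim}

\begin{proof}
For $\tau>0$, the set
$\Gamma_\tau:=\{\gamma\in\Gamma\colon|\wh u(\gamma)|\ge\tau\}$ is finite. Let
  $$ t:=\sum_{\gamma\in\Gamma_\tau}\wh u(\gamma)\wh v(\gamma)\,\gamma. $$
The Fourier series of $F$ converges absolutely, so that $\|F-t\|_\infty\to0$
as $\tau\to0$.

By Claim~\ref{m:limit}, we have $\wh u(\gamma)=\lim\wh{1_{A_j}}(\gamma_j)$ and
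$\wh v(\gamma)=\lim\wh{1_{B_j}}(\gamma_j)$ for every $\gamma\in\Gamma$. For
almost all $j$, each character $\chi$ of $G_j$ with
$|\wh{1_{A_j}}(\chi)|\ge2\tau$ is of the form $\gamma_j$ with
$\gamma\in\Gamma_\tau$; for otherwise, the exceptional characters would
represent yet another element of $\Gamma_\tau$. Letting
$F_j:=1_{A_j}*1_{B_j}$ and using Parseval's identity, we get
$\lim\|F_j-t_j\|_2\le2\tau$. Since $F_j$ vanishes outside $S_j$,
  $$ \Big|\int(1-s)t\Big|
               =\big|\lim\E\,(1-1_{S_j})(t_j-F_j)\big|\le2\tau. $$
Letting $\tau\to0$ we obtain $\int(1-s)F=0$, which proves the claim.
\end{proof}

Write $\alpha:=\int u=\lim|A_j|/|G_j|$ and $\beta:=\int v=\lim|B_j|/|G_j|$. By
Claim~\ref{m:full}, we have $\mu(S)\le\int s=\lim|S_j|/|G_j|$. Apply
Theorem~\ref{t:compact} to the densities $u/\alpha\le1/\alpha$ and
$v/\beta\le1/\beta$, with $0.95\eps$ in place of $\eps$. We get a closed
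subgroup $H\le\Omega$ such that $S$ has density at least $1-0.95\eps$ in some
$H$-coset. Comparing the constants in Theorem~\ref{t:compact}
with those in~\eqref{e:rank}, we see that $r:=\codim H$ satisfies
$r\le0.95\lim r_j$. Hence, $r\le r_j$ for almost all $j$.

Since $S$ is open, its density in a coset is a lower semicontinuous function
on $\Omega/H$. This function thus exceeds $1-0.96\eps$ on a nonempty open set.
Take a continuous probability density on $\Omega/H$ supported in this set, and
approximate it uniformly by nonnegative trigonometric polynomials. In view of
Claim~\ref{m:full}, we obtain a trigonometric polynomial $t\ge0$, with all
frequencies in the annihilator $H^\perp$, such that
\begin{equation}\label{e:test}
  \int t=1\quad\text{and}\quad\lim\E\,1_{S_j}t_j=\int st>1-0.97\eps.
\end{equation}

The quotient $\Omega/H$ is a compact abelian Lie group of dimension $r$.
Consequently, $H^\perp$ is generated by a finite subgroup $\Theta$ and $r$
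further characters $\chi^{(1)}\longc\chi^{(r)}$. Let $G_j'$ be the common
kernel of the characters $\theta_j$ with $\theta\in\Theta$. For almost all $j$
these characters form a group, and then $G_j'$ has index at most $|\Theta|$.
Consider the Bohr sets
  $$ \cB_j:=\{y\in G_j'\colon|\chi^{(i)}_j(y)-1|\le1/j,\ 1\le i\le r\}. $$
For almost all $j$, the function $t_j$ is one and the same polynomial in the
characters $\theta_j$, $\chi_j^{(i)}$, and their conjugates. Therefore
$|t_j(x-y)-t_j(x)|=O(1/j)$ uniformly in $x\in G_j$ and $y\in\cB_j$. It follows
that, uniformly over all nonempty sets $P\seq\cB_j$,
  $$ \E_x\,t_j(x)\,\frac{|(x+P)\cap S_j|}{|P|}
       =\frac1{|P|}\sum_{y\in P}\E_x\,1_{S_j}(x)\,t_j(x-y)
       =\E\,1_{S_j}t_j+O(1/j). $$
By~\eqref{e:mean} and~\eqref{e:pos}, the weights $t_j$ have mean value
$1+o(1)$ and are bounded from below by $-o(1)$. We now conclude
from~\eqref{e:test} that for almost all $j$, every nonempty set $P\seq\cB_j$
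has a translate with at least $(1-\eps)|P|$ elements in $S_j$.

Thus, for almost all $j$, the subgroup $G_j'$ has index at most $j$, and the
Bohr set $\cB_j$, of radius $1/j$ and rank $r\le r_j$, has the property
required. This contradicts the choice of $A_j$ and $B_j$. \qed

\end{document}
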